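\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=30mm]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\newtheorem{construction}[proposition]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ks}{ks}

\begin{document}

\title{Corks for exotic families of 4-manifolds}
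\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a cork theorem for bundles of 4-manifolds over bases of arbitrary dimension. Every compact, simply-connected, smooth 4-manifold $X$ contains an open set $R$ homeomorphic to $\R^4$ with the following property. Any smooth $X$-bundle over a closed oriented manifold that is topologically trivial, compatibly with tangent bundles, is supported in $R$ after a degree one change of base. For arbitrary fundamental group the same holds with $R$ an open topological 1-handlebody. Over the circle no change of base is needed. This localizes the exotic diffeomorphisms of any compact 4-manifold, provided that a Kirby--Siebenmann class vanishes.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is exotic bundles of 4-manifolds, and we ask how much of the fibre is needed to support one.

Let $X$ be a compact, connected, smooth 4-manifold. Diffeomorphisms, isotopies and bundles are always trivial near $\partial X$. A smooth $X$-bundle is \emph{supported in} an open set $R\subseteq \Int X$ if its structure group reduces to the diffeomorphisms supported in some compact subset of $R$.

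The Cork Theorem \cite{CFHS,Mat} confines the difference between two smoothings of a closed, simply-connected 4-manifold to a contractible submanifold. An older version confines it to a compact subset of an exotic $\R^4$; see \cite{DF}. Krushkal, Mukherjee, Powell and Warren \cite{KMPW} proved an analogue for diffeomorphisms, that is for bundles over the circle. They showed that if $X$ is simply-connected and $f\#\Id$ is isotopic to the identity of $X\# S^2\times S^2$, then $f$ can be isotoped into a contractible submanifold. Exotic bundles also exist over bases of arbitrarily high dimension \cite{AR,Wat}, and these lie beyond the one-parameter Cerf theory used in \cite{KMPW}.

Let $E\to B$ be a smooth $X$-bundle, with its fibre over a base point $b_0$ identified with $X$. A topological trivialization of $E$ produces two vector bundle structures on the vertical tangent microbundle of $X\times B$. Their difference is a section of a bundle with fibre $\Top(4)/O(4)$. We call $E$ \emph{formally trivial} if it has a topological trivialization for which this section is homotopic to the standard one over $Y\times B$, relative to $\partial X\times B$ and $Y\times\{b_0\}$. Here $Y$ is the union of $\partial X$ and a 2-skeleton of $X$. This includes all bundles that are trivial as formally smooth bundles in the sense of \cite{LX}. If $\dim B\leq 2$, it only asks for a topological trivialization with vanishing Kirby--Siebenmann class over $Y\times B$.

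Our main result is a cork theorem in all degrees.

\begin{theorem}[Cork theorem for families]\label{thm:main}
Let $X$ be a compact, simply-connected, smooth 4-manifold. There is an open set $R\subseteq \Int X$, homeomorphic to $\R^4$, with the following property. For every formally trivial $X$-bundle $E$ over a closed, connected, oriented manifold $B$, there is a closed oriented manifold $B'$ and a degree one map $p\colon B'\to B$ such that $p^*E$ is supported in $R$.
\end{theorem}

The set $R$ is independent of $B$ and $E$, and the map $p$ is bordant to the identity.

\begin{remark}
The hypothesis is the natural one, since by the Alexander trick every bundle supported in $R$ is formally trivial. A compact subset of $R$ lies in a locally flat 4-ball, so each $p^*E$ is supported in such a ball. The ball cannot be smooth in general, by the proof of \cite[Theorem~1.7]{KMPW}.
\end{remark}

Theorem~\ref{thm:main} comes from a result that holds for every fundamental group.

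\begin{theorem}\label{thm:general}
Let $X$ be any compact, connected, smooth 4-manifold. There is an open set $R_1\subseteq \Int X$, homeomorphic to the interior of a 1-handlebody, for which the conclusion of Theorem~\ref{thm:main} holds. Moreover, suppose that a diffeomorphism $f\colon X\to X$ is topologically isotopic to $\Id$ by an isotopy whose Kirby--Siebenmann class in $H_2(X;\Z/2)$ vanishes. Then $f$ is smoothly isotopic to a diffeomorphism with compact support in $R_1$.
\end{theorem}

See \cite{OPRW} for this Kirby--Siebenmann class.

The proofs study the complement of the support. We replace the 2-cells of $Y$ by infinitely refined Casson handles, and call the result a \emph{Casson complex} $K$. Write $\E(K,O)$ for the space of germs of smooth embeddings of $K$ in a 4-manifold $O$. An open subset $O'\subseteq O$ is \emph{absorbing} if, roughly, $O$ can be pushed into $O'$ by a topological isotopy. The precise definitions are in Sections~\ref{sec:prelim} and~\ref{sec:complexes}. The following statement says that, homologically, a Casson complex does not notice exotic collars.

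\begin{theorem}\label{thm:invariance}
If $K$ is a Casson complex and $O'\subseteq O$ is absorbing, then $\E(K,O')\to\E(K,O)$ is an isomorphism on integral homology.
\end{theorem}

\begin{remark}
The existence part of the case of $H_0$ develops Casson's construction \cite{Cas} and Quinn's handle straightening \cite{Q82}; compare \cite{Gom}. The choice of $K$ is in the spirit of the universal smoothing of Freedman and Taylor \cite{FT}. To pass to higher degrees we use Stallings' dual skeleton trick, and the device of choosing regular values locally in a family, familiar from \cite{GRW}. The last step is a homological substitute for the Kirby--Siebenmann bundle theorem \cite[Essay~II]{KS}.
\end{remark}

There are two things that we do not prove. We do not remove the change of base when $\dim B\geq2$, and our corks are open manifolds rather than compact smooth ones.

\begin{question}
Is the map in Theorem~\ref{thm:invariance} a weak homotopy equivalence? Can one always take $p=\Id$ in Theorem~\ref{thm:main}?
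\end{question}

\subsection*{Applications of the cork theorem for families}
A degree one change of base loses no cohomological information. So the invariants of formally trivial bundles can all be computed on bundles supported in $R$.

\begin{corollary}\label{cor:applications}
Let $X$ and $R$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[(i)]
\item A class in $H^*(B\!\Diff_\partial(X))$ that is nonzero on a formally trivial bundle over a closed oriented manifold is nonzero in $H^*(B\!\Diff_c(R))$.
\item The image of $\pi_0\Diff_c(R)\to\pi_0\Diff_\partial(X)$ consists of exactly the classes that are topologically isotopic to the identity.
\end{enumerate}
\end{corollary}

For instance, the Dehn twist on $K3\# K3$ considered in \cite[Question~1.5]{KMPW} can be isotoped into a locally flat ball. Applying (ii) to Ruberman's examples \cite{Rub} gives an exotic $\R^4$ whose compactly supported mapping class group has abelianization of infinite rank. In contrast, Konno and Mallick \cite{KM} showed that a compact contractible submanifold cannot in general carry all exotic diffeomorphisms at once.

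\subsubsection*{Organization}
Section~\ref{sec:prelim} collects background on topological 2-handles. Sections~\ref{sec:existence} and~\ref{sec:uniqueness} prove existence and uniqueness results for their smooth embeddings. In Section~\ref{sec:complexes} we introduce Casson complexes, and in Section~\ref{sec:families} we prove Theorem~\ref{thm:invariance}. Section~\ref{sec:corks} deduces the cork theorems and Corollary~\ref{cor:applications}.

\section{Absorbing sets and topological 2-handles}\label{sec:prelim}

We use the smooth and topological \cite{EK} isotopy extension theorems without comment. We also use that homotopic embeddings of a graph in a 4-manifold are isotopic.

\subsection{Absorbing sets}

\begin{definition}
An open subset $O'$ of a 4-manifold $O$ is \emph{absorbing} if, for all compact sets $P\subseteq O$ and $Q\subseteq O'$, some compactly supported topological isotopy of $O$ fixes $Q$ and moves $P$ into $O'$.
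\end{definition}

The model is an open regular neighborhood inside a larger one, or the image of such a pair under a homeomorphism.

\begin{lemma}\label{lem:absorbing}
Let $O'\subseteq O$ be absorbing.
\begin{enumerate}[(i)]
\item The inclusion induces weak equivalences on all ordered configuration spaces, and this persists when a compact subset of $O'$ is deleted from both manifolds.
\item If $O''\subseteq O'$ is absorbing in $O$, then it is absorbing in $O'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the definition, since spheres and discs are compact. For (ii), take compact sets $P\subseteq O'$ and $Q\subseteq O''$, and enlarge them to compact neighborhoods. Let $\psi_t$ be an isotopy of $O$ that fixes $Q$ and moves $P$ into $O''$. Choose a homeomorphism $\chi$ of $O$ that fixes $P\cup Q\cup\psi_1(P)$ and takes $\bigcup_t\psi_t(P)$ into $O'$. Then $\chi\psi_t$ moves $P$ into $O''$ within $O'$. Now apply isotopy extension.
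\end{proof}

\subsection{Handles}
A \emph{handle} is a smooth manifold $H$ with a homeomorphism $D^2\times\R^2\to H$ that is smooth near the attaching circle $\partial D^2\times\{0\}$. Let $H(r)$ be the image of $D^2\times\{|y|<r\}$. A \emph{subhandle} is the image of some $H(r)$ under an isotopy with compact support in $\Int H$. Subhandles are again handles, and they are absorbing. Embeddings of handles take boundary to boundary. Their isotopies are fixed near the boundary; if an isotopy is fixed near the attaching circle, this can be arranged by passing to some $H(r)$.

A smoothly immersed disc $D\subseteq H$ is \emph{standard} if the homeomorphism $D^2\times\R^2\to H$ can be isotoped so that it is smooth near, and maps onto $D$, a disc obtained from $D^2\times\{0\}$ by finger moves. Then $\pi_1(H\sm D)\cong\Z$. So every finger move on $D$ is trivial, can be made arbitrarily close to $D$, and produces a standard disc.

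A regular neighborhood of a standard disc is a kinky handle. As in Casson's standard embedding \cite{Cas}, it has disjoint \emph{caps} in $H$, one for each double point. These are handles attached along the usual framed curves, and together with the kinky handle they form a subhandle, up to a collar. Choosing standard discs in the caps, then in their caps, and so on, produces a \emph{standard Casson handle} in $H$.

\begin{theorem}\label{thm:casson}
Every handle $H$ contains a standard disc. Every standard Casson handle in $H$ contains a subhandle of $H$.
\end{theorem}

\begin{proof}
The first statement is Quinn's handle straightening theorem \cite[Theorem~2.2.2]{Q82}, \cite[Theorem~8.1A]{FQ}. By Freedman \cite{Fre}, a Casson handle $CH$ is homeomorphic to $D^2\times\R^2$ relative to its attaching region. Its core $\Delta$ lies in a finite tower $T$. Attaching the caps to $T$ gives a subhandle, so $\pi_1(T\sm\Delta)\to\pi_1(H\sm\Delta)$ is onto. This map factors through $\pi_1(CH\sm\Delta)\cong\Z$. Two locally flat discs in $D^4$ with the same boundary and with infinite cyclic group are isotopic \cite[Theorem~1.2]{CP}. Hence $\Delta$ is isotopic to the core of $H$, and each of its neighborhoods contains a subhandle.
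\end{proof}

Let $k_t\colon H\to O$ be a topological isotopy between smooth embeddings. Pulling back along its track gives a smoothing of $H\times I$, which is the product smoothing over $H\times\partial I$ and $\partial H\times I$. Its Kirby--Siebenmann class \cite{KS} is an element
\[\ks(k)\in H^3(D^2\times I,\partial(D^2\times I);\Z/2)\cong\Z/2.\]
It is additive, invariant under homotopy of $k$ relative to its ends, and zero for smooth isotopies.

\section{Moving a 2-handle into an absorbing set}\label{sec:existence}

\begin{lemma}\label{lem:one-disc}
Let $h_t\colon H\to O$ be a topological isotopy with $h_0$ smooth. Then there is a standard disc $D\subseteq H$ such that $h_0(D)$ can be moved into $h_1(H)$ by a smooth ambient isotopy supported in $\bigcup_t h_t(H)$.
\end{lemma}

\begin{proof}
Each $h_t(H)$ is a handle, with the smooth structure from $O$. Choose $0=t_0<\dots<t_n=1$ so that $h_t(\ol{H(1)})\subseteq h_{t_i}(H)$ for $t\in[t_i,t_{i+1}]$. Then $h_{t_{i+1}}(H(1))$ is a subhandle of both $h_{t_i}(H)$ and $h_{t_{i+1}}(H)$. Let $D_{i+1}$ be a standard disc in it, and let $D_0$ be a standard disc in $h_0(H)$.

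The discs $D_i$ and $D_{i+1}$ are both standard in $h_{t_i}(H)$. They are homotopic and have the same normal Euler number, so they are regularly homotopic. They therefore become ambient isotopic after finger moves on each \cite[\S1.6]{FQ}. All these finger moves are trivial, so they can be carried through the isotopies. After enough of them, $D_0$ is isotopic to a disc close to $D_n$.
\end{proof}

\begin{proposition}\label{prop:existence}
Let $O'\subseteq O$ be absorbing. Let $H^1,\dots,H^r\subseteq O$ be disjoint handles whose attaching circles lie in $O'\cap\partial O$. Then there are subhandles $G^j\subseteq H^j$ and a smooth isotopy, compactly supported in $\Int O$, that moves every $G^j$ into $O'$.
\end{proposition}

\begin{proof}
We build standard Casson handles in the $H^j$ one disc at a time, in such a way that every finite stage is smoothly isotopic into $O'$. Suppose that the compact part $C$ built so far has been moved into $O'$, carrying the other handles along. Let $H$ be the next handle to be treated, which is either some $H^j$ or a cap. Since $O'$ is absorbing, a topological isotopy moves $H(1)$ into $O'$ while fixing neighborhoods of $C$ and of the attaching circle. Apply Lemma~\ref{lem:one-disc} in $O\sm\Int C$. It gives a standard disc in $H$ that can be moved smoothly into $O'$ without moving $C$. Add a thin neighborhood of this disc to $C$ and continue.

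By Theorem~\ref{thm:casson}, the resulting Casson handles contain subhandles $G^j$. We may take these to have compact closure, and then they lie in a finite stage.
\end{proof}

\begin{corollary}\label{cor:transport}
Let $h_t\colon H\to O$ be a topological isotopy with $h_0$ smooth. Then there is a subhandle $G$ and a smooth isotopy $e_t\colon G\to O$ with $e_0=h_0|_G$ and $e_t(G)\subseteq h_t(H)$ for all $t$.
\end{corollary}

\begin{proof}
Subdivide $I$ so that $h_s(H(1))\subseteq h_t(H(2))$ and $h_s(H(2))\subseteq h_t(H)$ whenever $s,t\in[t_i,t_{i+1}]$. Suppose that a subhandle has been moved into $h_{t_i}(H(1))$. Apply Proposition~\ref{prop:existence} in $h_{t_{i+1}}(H(2))$ to move a smaller subhandle into $h_{t_{i+1}}(H(1))$, and perform this isotopy during $[t_i,t_{i+1}]$.
\end{proof}

\section{Uniqueness for 2-handles}\label{sec:uniqueness}

In this section we prove the following statement.

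\begin{proposition}\label{prop:uniqueness}
Let $G$ be a subhandle of $H$. Let $e\colon G\to H$ be a smooth embedding that is topologically isotopic to the inclusion, by an isotopy with $\ks=0$. Then the restriction of $e$ to some smaller subhandle is smoothly isotopic to the inclusion.
\end{proposition}

The idea is to realize $e$ by a smoothly trivial $h$-cobordism, and then to move the handle off the Whitney discs that trivialize it.

\subsection{Two lemmas on Whitney discs}
Let $A=\bigsqcup A_i$ and $B=\bigsqcup B_i$ be transverse links of framed 2-spheres with $A_i\cdot B_j=\delta_{ij}$. A \emph{complete pairing} matches points of opposite sign in each $A_i\cap B_j$, leaving out one point of each $A_i\cap B_i$. A \emph{complete system} consists of disjoint, framed, smoothly embedded Whitney discs for such a pairing, with interiors disjoint from $A\cup B$. The next lemma is a form of the moves in \cite[\S4]{Q86} and \cite{GGH}.

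\begin{lemma}\label{lem:pairing}
In a simply-connected 4-manifold, if $(A,B)$ has one complete system, then every complete pairing is realized by a complete system.
\end{lemma}

\begin{proof}
The given system presents $(A,B)$ as the result of finger moves on a geometrically dual pair. The complement of that pair is simply-connected, so any two fingers from $B_j$ to $A_i$ can be placed side by side. In a 3-dimensional slice we then see an arc of $B_j$ crossing $A_i$ four times in a zigzag. The middle two points have an evident Whitney disc. After that Whitney move, the outer two points form a single finger, whose Whitney disc can be taken to miss the arcs that reverse the other Whitney moves. This gives a complete system in which two pairs have exchanged partners.

Similarly, a finger placed next to an unpaired point gives three crossings, and the middle one can be paired with either neighbor. These exchanges connect all complete pairings.
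\end{proof}

\begin{lemma}\label{lem:top-isotopy}
Let $N$ be a compact, simply-connected, spin topological 4-manifold with connected boundary and zero intersection form. Let $V$ and $W$ be collections of disjoint, proper, locally flat discs with the same framed boundary and with simply-connected complements. If $V_k$ is homologous to $W_k$ for each $k$, then $V$ and $W$ are ambient isotopic relative to $\partial N$.
\end{lemma}

\begin{proof}
The exteriors $N_V$ and $N_W$ have the same connected boundary, on which they induce the same spin structure. Their intersection forms are zero, so the identity of the boundary determines a compatible isometry, and their Kirby--Siebenmann invariants agree. By Boyer \cite[Theorem~0.7, Proposition~0.8]{Boy}, the identity of the boundary extends to a homeomorphism. Thus there is a homeomorphism $\psi$ of $N$, fixing $\partial N$, with $\psi(W)=V$.

For manifolds such as $N$ and $N_V$, the variation $x\mapsto x-\psi(x)$ identifies the topological mapping class group with $\Lambda^2H_1(\partial N)^*\cong\Lambda^2H_2(N)$ \cite[Corollary~D]{OP}. The variation of $\psi$ vanishes on the classes $[W_k]=[V_k]\in H_2(N,\partial N)$, whose annihilator is the summand $H_2(N_V)\subseteq H_2(N)$. So it lies in $\Lambda^2H_2(N_V)$. After composing with a homeomorphism supported in $N_V$, the map $\psi$ is isotopic to the identity.
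\end{proof}

\subsection{Proof of Proposition \ref{prop:uniqueness}}
We shrink $G$ whenever necessary, starting by making $\ol G$ compact.

\emph{Step 1: a stable diffeomorphism.}
Extend the given isotopy to an ambient isotopy $h_t$, compactly supported in $\Int H$, with $h_1=e$ near $\ol G$. Its track has a compactly supported Kirby--Siebenmann class on $H\times I$, relative to $H\times\{0\}$, $\ol G\times\{1\}$ and $\partial H\times I$. Since $\ks=0$, this class lifts to cohomology relative to $H\times\{0\}\cup(\ol G\cup\partial H)\times I$, which vanishes. So the obstruction to smoothing $h_1$ relative to $\ol G$ is zero.

A homeomorphism of compact smooth 4-manifolds with zero obstruction is homotopic to a diffeomorphism, relative to the boundary, after connected sum with copies of $S^2\times S^2$ \cite[Theorem~8.6]{FQ}; see also \cite{Gal}. Apply this to a large compact submanifold of $\Int H\sm\ol G$. We obtain a diffeomorphism $\varphi$ of $M=H\#^g S^2\times S^2$, compactly supported in $\Int M$, that agrees with $e$ near $\ol G$. It is homotopic to $h_1\#\Id$ as a map $M\sm\ol G\to M\sm e(\ol G)$. The sums are formed away from $\ol G$ and $e(\ol G)$.

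After increasing $g$, we may assume that $\varphi$ is smoothly isotopic to the identity. Indeed, the support of $\varphi$ is surrounded by a topological collar $S^3\times\R$. A smooth connected cross-section of this collar is spin, so surgery on a spin-framed link turns it into $S^3$. The same surgery on the collar adds $S^2\times S^2$ summands. After adding them, $\varphi$ is supported in a compact, simply-connected, smooth manifold with boundary $S^3$, and acts trivially on its homology. Such a diffeomorphism is stably isotopic to the identity, by \cite[Theorem~3.7]{Sae} or \cite[Theorem~B]{OP}, which rest on \cite{Q86,GGHKP} or \cite{Gab}.

\emph{Step 2: smooth Whitney discs.}
Let $A$ and $B$ be the standard dual links in the $S^2\times S^2$ summands. Put $M_0=M\sm e(\ol G)$, so $\pi_1(M_0)\cong\Z$. The links $A$ and $\varphi(B)$ lie in $M_0$, and their intersection matrix over $\Z[\Z]$ is the identity. They have geometric duals in $M_0$, namely $B$ and $\varphi(A)$.

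Since $\varphi(B)$ is isotopic to $B$ in $M$, it is obtained from $B$ by finger moves with $A$ followed by Whitney moves \cite[\S4]{Q86}. Reversing the Whitney moves, we find a link $B'$, obtained from $\varphi(B)$ by finger moves, such that $(A,B')$ has a complete system in $M$. The arcs guiding these finger moves can be taken in $M_0$. Using the geometric duals, further finger moves arrange that $\pi_1(M_0\sm(A\cup B'))\cong\Z$ \cite{Cas}, \cite[\S7.1]{FQ}.

The equivariant intersection matrix is still the identity, so there is a complete pairing that only matches points with the same element of $\Z$. By Lemma~\ref{lem:pairing} it is realized by a complete system $V$. The discs $V$ may meet $e(G)$, but their boundaries are null-homotopic in $M_0$.

\emph{Step 3: topological Whitney discs.}
Let $\ol M\cong D^4\#^gS^2\times S^2$ be a compact topological submanifold of $M$, obtained from a large closed subhandle, that contains everything constructed so far. Join each component of $A\cup B'$ to $\partial\ol M$ by an arc missing $V$ and $e(\ol G)$. Let $N$ be the exterior of $A\cup B'$ and these arcs, and put $N_0=N\sm e(\ol G)$. Then $\pi_1(N_0)\cong\Z$, and $N$ and $N\sm V$ are simply-connected. By duality, $H_2(N)$ is generated by the Clifford tori at the points of $A\cap B'$. These lie in $\partial N$, so $N$ is as in Lemma~\ref{lem:top-isotopy}.

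The Clifford tori lift to the boundary of the universal cover of $N_0$. They thus define classes in $\pi_2(N_0)$ on which the equivariant intersection form $\lambda$ vanishes. Let $T_k$ be the class of a torus at a corner of $V_k$. Choose immersed discs $W_k\subseteq N_0$ with the same framed boundary as $V_k$. Adding Clifford classes, we can make $W_k$ homologous to $V_k$ in $N$. With suitable base paths, $\lambda(W_k,T_l)=\delta_{kl}$.

The hermitian matrix $\lambda(W_k,W_l)$ has entries in the augmentation ideal, because the $V_k$ are disjoint and framed. It can therefore be written as $L+\ol L{}^{T}$, where $L$ also has entries in that ideal. Subtract from each $W_k$ the corresponding combination of the $T_l$. This kills $\lambda(W_k,W_l)$ and does not change the classes of the discs in $N$. Add local kinks so that the $W_k$ and $T_k$ are framed. Their self-intersection numbers then vanish too, since $\Z$ has no 2-torsion.

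The disc embedding theorem for the good group $\Z$ \cite[Corollary~5.1B]{FQ}, \cite[Theorem~A]{PRT} replaces the $W_k$ by homotopic, disjoint, locally flat discs in $N_0$, with the same framed boundary and with geometric duals. By Lemma~\ref{lem:top-isotopy}, $W$ is isotopic to $V$ in $N$. As $e(G)$ misses $W$, it can be moved off $V$ by a topological isotopy in $M\sm(A\cup B')$. By Corollary~\ref{cor:transport}, after shrinking $G$, the embedding $e$ is smoothly isotopic in $M\sm(A\cup B')$ to an embedding $e'$ that misses $V$.

\emph{Step 4: conclusion.}
Surgery on either $A$ or $B$ recovers $H$. Write $j_A$ and $j_B$ for the resulting embeddings of the exteriors of these links in $H$. Using $\varphi^{-1}$ and the finger moves, we obtain an embedding $j_{B'}$ of the exterior of $B'$. We have $j_Ae=e$, while $j_{B'}e$ is the inclusion $\iota$.

The Whitney moves along $V$ are supported away from $e'(G)$, and make $B'$ geometrically dual to $A$. A neighborhood of a dual pair of spheres becomes a 4-ball after surgery on either sphere, and every diffeomorphism of $S^3$ extends over $D^4$ \cite{Cerf}. Hence there is a diffeomorphism $\Psi$, compactly supported in $\Int H$, with $j_Ae'=\Psi j_{B'}e'$. It follows that there are smooth isotopies
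\[e=j_Ae\simeq j_Ae'=\Psi j_{B'}e'\simeq\Psi j_{B'}e=\Psi\iota .\]
Finally, $G$ is topologically isotopic off the support of $\Psi$. By Corollary~\ref{cor:transport} a subhandle is smoothly isotopic off it, and on that subhandle $\Psi\iota\simeq\iota$. \qed

\section{Casson complexes}\label{sec:complexes}

\subsection{The generic core}

\begin{construction}\label{con:core}
Put $H_0=D^2\times\Int D^2$. We choose handles $H_0\supseteq H_1\supseteq\cdots$, each a subhandle of the previous one with compact closure in it, such that:
\begin{itemize}
\item[$(*)$] for every $n$ and every subhandle $G$ of $H_n$, some $H_m$ can be moved into $G$ by a smooth isotopy of $H_n$.
\end{itemize}
Each $H_n$ has countably many subhandles such that every subhandle contains one of them, because a compact core is covered by finitely many basic open sets. So $(*)$ amounts to countably many requirements. Meet one of them at each stage, by applying Proposition~\ref{prop:existence} to the current handle $H_m\subseteq H_n$ and the absorbing set $G$. Put $\mathsf C=\bigcap_nH_n$.

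There are homeomorphisms $\phi_n$ of $H_0$, isotopic to the identity, with $\phi_n(H_0(r_n))=H_n$ and $\phi_{n+1}=\phi_n$ outside $H_0(r_n)$. We can arrange that $r_n\to0$. They then converge to a homeomorphism from $H_0\sm(D^2\times\{0\})$ to $H_0\sm\mathsf C$.
\end{construction}

\begin{definition}
Let $K_0$ be a compact, possibly empty, codimension zero submanifold of a smooth 4-manifold, containing its boundary. We call $K_0$ the \emph{base}. Let $Z^-$ be a compact subpolyhedron that collapses to the union of $K_0$ and a graph. A \emph{patch} is a smoothly embedded $D^2\times D^2$, disjoint from $K_0$, that meets $Z^-$ in $\partial D^2\times\{0\}$ or in $\partial D^2\times D^2$. Let $Z$ be the union of $Z^-$ and finitely many disjoint patches. We \emph{refine} a patch by replacing it with its copy of $\mathsf C$. The compact set $K\supseteq Z^-$ obtained by refining all the patches is a \emph{Casson complex}.
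\end{definition}

The basic example is the 2-skeleton of a triangulation, with one small patch in each triangle outside the base.

A Casson complex $K$ has a neighborhood basis $K_1\supseteq K_2\supseteq\cdots$, with $\ol K_{n+1}$ compact in $K_n$, obtained by applying the $\phi_n$ to open regular neighborhoods of the union of $Z^-$ and the cores of the patches. Each $K_n$ is absorbing in any open regular neighborhood of $Z$ that contains it. By Lemma~\ref{lem:absorbing}, $K_{n+1}$ is absorbing in $K_n$.

From now on all embeddings and isotopies are the identity near the base. For a smooth 4-manifold $O$ containing $K_0$, let $\E(K,O)$ be the colimit over $n$ of the singular complexes of the spaces of smooth embeddings $K_n\to O$. Thus a compact family in $\E(K,O)$ is defined on a single $K_n$. When we speak of an absorbing set $O'\subseteq O$, it is understood to contain the base.

\subsection{Isotopy classes of embeddings}

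\begin{proposition}\label{prop:pi0}
If $K$ is a Casson complex and $O'\subseteq O$ is absorbing, then $\pi_0\E(K,O')\to\pi_0\E(K,O)$ is a bijection.
\end{proposition}

\begin{proof}
Every neighborhood of $K$ contains one of the form $N\cup H^1\cup\dots\cup H^r$. Here $N$ is a thin regular neighborhood of $Z^-$, so it is built from $K_0$ with 0- and 1-handles, and each $H^j$ is the part of a copy of some $H_n$ outside $\Int N$. By $(*)$, for any subhandles $G^j\subseteq H^j$, the complex $K$ can be smoothly isotoped within this neighborhood into $N\cup\bigcup G^j$. So we may pass to subhandles freely.

To prove surjectivity, first isotope $N$ into $O'$, using that the pair $(O,O')$ is 1-connected. Then apply Proposition~\ref{prop:existence} in the exterior of $N$.

To prove injectivity, let $e_t$ be a smooth isotopy in $O$ whose ends lie in $O'$. Embedding calculus converges for handles of codimension at least three \cite{GW,GK}. It expresses the space of embeddings of $N$ as a homotopy limit of spaces of framed configurations. By Lemma~\ref{lem:absorbing}, the spaces of embeddings of $N$ in $O'$ and in $O$ are therefore weakly equivalent. So we can deform $e_t$, relative to its ends, until $e_t(N)\subseteq O'$ for all $t$. After an ambient isotopy of $O'$, we may assume that $e_t$ is constant near $N$.

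Now push the track of $e_t$ topologically into $O'$, fixing $e_0(N)$ and the images of $e_0$ and $e_1$. This gives a topological isotopy $h_t$ in $O'$ from $e_0$ to $e_1$. It is homotopic to $e_t$, so $\ks(h)=0$ on each handle $H=H^j$. Corollary~\ref{cor:transport} gives a subhandle $G$ and a smooth isotopy $e'_t\colon G\to h_t(H)$ that starts at $e_0$. Consider the topological isotopy
\[k_t=h_1h_t^{-1}e'_t\]
in the handle $e_1(H)$, from $e_1|_G$ to $e'_1$. The embeddings $h_uh_t^{-1}e_t'$, for $t\leq u\leq 1$, fill in a triangle with sides $e'$, $h$ and $k$. Hence $\ks(k)=0$. By Proposition~\ref{prop:uniqueness}, $e'_1$ and $e_1$ are smoothly isotopic in $e_1(H)$ after shrinking $G$. The isotopies for different $j$ are disjoint at each time, so they combine to an isotopy from $e_0$ to $e_1$ in $O'$.
\end{proof}

\begin{corollary}\label{cor:move}
If a neighborhood of a Casson complex $K\subseteq O$ is topologically isotopic into an open set $U\subseteq O$, then $K$ is smoothly isotopic into $U$.
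\end{corollary}

\begin{proof}
Let the isotopy $h_t$ be defined on $K_n$. Subdivide $I$ so that $h_{t_i}(K_{n+1})\subseteq h_{t_{i+1}}(K_n)$. Then apply Proposition~\ref{prop:pi0} successively to the absorbing inclusions $h_{t_i}(K_{n+1})\subseteq h_{t_i}(K_n)$.
\end{proof}

The next lemma turns information about $\pi_0$ into information in all degrees.

\begin{lemma}\label{lem:tight}
Let $B\subseteq A$ be Casson complexes with the same base, obtained from the same polyhedron $Z$, where $B$ refines the patches of $A$ and possibly some more. Choose their neighborhood bases with $B_n\subseteq A_n$. Let $K$ be a Casson complex whose base lies in that of $A$. Then for each $n$ there is an $m$ such that
\[H_*(\E(K,A_m),\E(K,B_m))\to H_*(\E(K,A_n),\E(K,B_n))\]
is zero.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:absorbing}, $B_n$ is absorbing in $A_n$. Surjectivity in Proposition~\ref{prop:pi0}, for $A$, gives an embedding $r\colon A_{n'}\to B_n$ that is isotopic in $A_n$ to the inclusion. Injectivity, for $B$, shows that after increasing $n'$ the restriction of $r$ to $B_{n'}$ is isotopic in $B_n$ to the inclusion.

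Thus every homology class of $\E(K,A_{n'})$ comes from $\E(K,B_n)$ at level $n$. Moreover, every class of $\E(K,B_{n'})$ that dies in $\E(K,A_{n'})$ dies in $\E(K,B_n)$. Repeat with $n'$ in place of $n$ to obtain $m$. The long exact sequences of the pairs give the result.
\end{proof}

\begin{remark}
The two isotopies in this proof are not known to be compatible. This is why we obtain homology equivalences, and why Theorem~\ref{thm:main} involves a change of base.
\end{remark}

\section{Families of embeddings of a Casson complex}\label{sec:families}

We need the following variant of the method of acyclic carriers.

\begin{lemma}\label{lem:carriers}
Let $\Lambda$ be a finite simplicial complex and $f\colon C_*(\Lambda)\to C$ a chain map. Suppose that each simplex $\tau$ has an inner and an outer pair of subcomplexes $(\mathcal A'_\tau,\mathcal B'_\tau)\subseteq(\mathcal A_\tau,\mathcal B_\tau)$ of $C$, such that:
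\begin{enumerate}[(a)]
\item $f(\tau)\in\mathcal A'_\tau$;
\item $(\mathcal A_\rho,\mathcal B_\rho)\subseteq(\mathcal A'_\tau,\mathcal B'_\tau)$ for each proper face $\rho$ of $\tau$;
\item the inclusion of the inner pair in the outer pair is zero on homology.
\end{enumerate}
Then there is a chain homotopy $D$ with $D\tau\in\mathcal A_\tau$ and $(f-\partial D-D\partial)\tau\in\mathcal B_\tau$ for all $\tau$. We can take $D=0$ on any subcomplex on which $f(\tau)\in\mathcal B_\tau$.
\end{lemma}

\begin{proof}
Suppose that $D$ is defined on the faces of $\tau$. Then $f(\tau)-D\partial\tau$ lies in $\mathcal A'_\tau$, and its boundary $(f-\partial D-D\partial)\partial\tau$ lies in $\mathcal B'_\tau$. By (c) it equals $\partial D\tau$ modulo $\mathcal B_\tau$, for some $D\tau\in\mathcal A_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:invariance}]
Represent a class in $H_*(\E(K,O),\E(K,O'))$ by a cycle in a finite simplicial pair $(\Lambda,\Lambda_0)$ and a family $e_s\colon K_n\to O$, $s\in\Lambda$. Increasing $n$, we may assume that all the images lie in a compact set $P\subseteq O$, and that those with $s\in\Lambda_0$ lie in the interior of a compact set $Q\subseteq O'$. We show that the class is zero.

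\emph{Step 1: changing the source.}
Triangulate a compact smooth submanifold of $K_n$ that contains $\ol K_{n+1}$ in its interior, with $K_0$ as a subcomplex. Let $Y$ be the union of $K_0$ and the 2-skeleton. Placing a patch in each triangle outside $K_0$ gives a Casson complex $K'\subseteq K_n$. We claim that it suffices to prove that the restriction of our class to $K'$ is zero, for some choice of patches.

The set $K_{n+1}$ is topologically a regular neighborhood of the union of $K_0$ and a 2-complex. We may move this 2-complex off the graph dual to $Y$, then into a thin neighborhood of $Y$, and then by some $\phi_m$ into any given neighborhood of $K'$. By Corollary~\ref{cor:move}, $K$ is smoothly isotopic within $K_n$ into any neighborhood of $K'$. Precomposing with such an isotopy proves the claim.

\emph{Step 2: removing the 3-handles of the target.}
Choose a topological isotopy $\psi_t$ that fixes $Q$ and moves $P$ into $O'$. Let $Q'\subseteq O'$ be a compact smooth submanifold containing $Q\cup\psi_1(P)$ in its interior. Let $P'\subseteq O$ be a compact smooth submanifold containing $Q'$, $P$ and the support of $\psi$ in its interior. Choose a handle decomposition of $P'$ relative to $Q'$. The cocores of its 3- and 4-handles form a graph $\Gamma$.

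The homotopy $\psi_t^{-1}$ moves $\Gamma$ off $P$, fixing its endpoints and avoiding $Q$. So there is a smooth ambient isotopy that does the same. After applying its inverse to our family, all the images lie in the interior of a compact submanifold
\[S=Q'\cup(\text{handles of index at most }2).\]
The family over $\Lambda_0$ has not moved.

\emph{Step 3: local transversality.}
Write each 2-handle of $S$ as $D^2\times D^2$, and project it to the first factor. Fix a centre in each triangle of $Y$. For any one $s$, a generic point $p\in\Int D^2$ is a regular value for all the triangles of $e_s(Y)$, and is not the image of an edge or a centre. This is an open condition in $(s,p)$.

We can therefore find a finite open cover $U_1,\dots,U_q$ of $\Lambda$, disjoint discs $D_1^+,\dots,D_q^+\subseteq\Int D^2$, and small patches at the centres, with the following property. Let $P_i^+$ be the union of the copies of $D_i^+\times D^2$ in all the 2-handles of $S$. For $s\in U_i$, the set $P_i^+$ misses the images of the edges and patches of $Y$, and $e_s(Y)$ crosses it transversely in finitely many \emph{sheets}, each a graph over $D_i^+$. This choice of patches fixes $K'$. Let $P_i\subseteq P_i^+$ be defined in the same way from a smaller concentric disc.

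Choose closed sets $F_i\subseteq U_i$ whose interiors cover $\Lambda$. For a simplex $\tau$ put
\[I(\tau)=\{i:\tau\subseteq F_i\}\subseteq J(\tau)=\{i:\tau\cap F_i\neq\emptyset\}.\]
Subdivide $\Lambda$ so that $I(\tau)\neq\emptyset$, and so that $\tau\subseteq U_i$ for all $i\in J(\tau)$. Passing to a face enlarges $I(\tau)$ and shrinks $J(\tau)$.

\emph{Step 4: two systems of carriers.}
For nonempty $I\subseteq\{1,\dots,q\}$, let $S_I$ be obtained from $S$ by refining the components of $P_i$ for all $i\in I$. Each 2-handle of $S$ has been punctured, so what remains outside these patches collapses to the union of $Q'$ and a graph. Hence $S_I$ is a Casson complex with base $Q'$. Let $S_*$ be the one with $I=\{1,\dots,q\}$. Lemma~\ref{lem:tight} applies to the pairs
\begin{equation}\label{eq:second}
S_*\subseteq S_{I(\tau)}.
\end{equation}

Next, for $s\in\tau$ define
\begin{equation}\label{eq:first}
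A_\tau(s)=e_s(K')\cup\bigcup_{i\in J(\tau)}P_i^+,\qquad B_\tau(s)=A_\tau(s)\cap S_{I(\tau)}.
\end{equation}
We claim that these are Casson complexes with base $K_0$, to which Lemma~\ref{lem:tight} applies. The patches of $A_\tau(s)$ are those of $e_s(K')$. For $B_\tau(s)$ we also use the components of $P_i$ with $i\in I(\tau)$. In each triangle, the complement of the patch and the sheets is a planar surface, with a free boundary circle at the patch. It collapses to a graph containing its other boundary circles. What remains is the union of $K_0$, a graph, and components of the $P_i^+$. These components are balls, or copies of $S^1\times D^3$ if $P_i$ has been removed, and they collapse to graphs too. This proves the claim.

As $s$ varies in $\tau$, the part of $e_s(K')$ outside the $P_i^+$ moves by an isotopy and stays transverse to their boundaries. By isotopy extension, the pair \eqref{eq:first} moves by an ambient isotopy that preserves each $P_i^+$ and fixes each $P_i$, for $i\in J(\tau)$. So Lemma~\ref{lem:tight} applies equally to fibrewise neighborhoods over $\tau$. Both members of each of the pairs \eqref{eq:second} and \eqref{eq:first} shrink, or stay the same, when $\tau$ is replaced by a face.

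\emph{Step 5: conclusion.}
By Proposition~\ref{prop:pi0}, some neighborhood $\Omega$ of $S_*$ is smoothly isotopic into $O'$ relative to $Q'$. Working downward in the dimension of $\tau$, use Lemma~\ref{lem:tight} to choose outer and inner neighborhoods of the pairs \eqref{eq:second}, with the neighborhoods of $S_*$ inside $\Omega$. We do this so that the singular chains of the spaces $\E(K',-)$ satisfy (b) and (c) of Lemma~\ref{lem:carriers}. Then do the same for the pairs \eqref{eq:first}, using chains in $\Lambda\times\E(K',O)$ that lie over $\tau$. Take the outer neighborhood of $B_\tau$ to lie in the inner neighborhood of $S_{I(\tau)}$.

Since $e_s(K')\subseteq A_\tau(s)$, we can apply Lemma~\ref{lem:carriers} to \eqref{eq:first}. The resulting chain map sends each $\tau$ into the inner neighborhood of $S_{I(\tau)}$. So we can apply the lemma again, to \eqref{eq:second}, and obtain a chain map into $\E(K',\Omega)$. Over $\Lambda_0$ the family lies in $\Int Q'$ and misses every $P_i^+$, so both chain homotopies can be taken to vanish there. Our class therefore comes from $H_*(\E(K',\Omega),\E(K',\Int Q'))$. The isotopy of $\Omega$ into $O'$ shows that it is zero.
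\end{proof}

\section{The cork theorems and their applications}\label{sec:corks}

Triangulate $X$ so that a collar $K_0$ of $\partial X$ is a subcomplex. Let $K$ be the Casson complex obtained from the union $Y$ of $K_0$ and the 2-skeleton, with one patch in each triangle outside $K_0$. Put
\[R_1=X\sm K.\]
By Construction~\ref{con:core}, $R_1$ is homeomorphic to $X\sm Y$, which is the interior of a 1-handlebody. Let $T$ be an open regular neighborhood of $Y$ containing the patches. Exhaust it by open regular neighborhoods $T_r$, for $r>0$, with compact closures and with $K\subseteq T_1$.

\subsection{Sliced smoothings}
A \emph{sliced smoothing} of $T$ over a compact manifold $B$ is a smooth structure on $T\times B$ for which the projection to $B$ is a submersion, and which is the product structure near $K_0\times B$. It need not be a bundle. For an open set $U\subseteq T$, let $\E_B(U)$ be the space of pairs $(b,e)$, where $e$ is the germ of a smooth embedding of $K$ in $U\times\{b\}$.

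\begin{proposition}\label{prop:sliced}
For a sliced smoothing over $B\times I$, the spaces $\E_{B\times\{0\}}(T)$ and $\E_{B\times\{1\}}(T)$ are joined by a zigzag of homology equivalences over $B$. If the smoothing is standard over $\{b_0\}\times I$, then the zigzag preserves the point given by $b_0$ and the inclusion of $K$.
\end{proposition}

\begin{proof}
Choose a connection that is trivial near $K_0$, and also over $\{b_0\}\times I$ if applicable. Given $\rho$ and $\varepsilon>0$, parallel transport along all sufficiently short paths is defined on $T_\rho$, and takes $T_u$ into $T_{u+\varepsilon}$ for all $u\leq\rho$.

We first show that, for any sliced smoothing over $B$ and any $r>0$, the map $\E_B(T_r)\to\E_B(T)$ is a homology equivalence. A relative cycle, parametrized by a finite complex $\Lambda$, lies in $(\E_B(T_u),\E_B(T_v))$ for some $v<r<u$. Choose $\varepsilon$ with $v+2(\dim\Lambda+1)\varepsilon<r$, and subdivide $\Lambda$ finely. Over a $j$-simplex take the inner carriers given by $(T_{u+2j\varepsilon},T_{v+2j\varepsilon})$, and the outer carriers given by the same formula with $j+1$. By parallel transport, the inclusion between them factors through the product of the simplex with a pair
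\[\big(\E(K,T_{u+(2j+1)\varepsilon}),\ \E(K,T_{v+(2j+1)\varepsilon})\big),\]
formed in a single smoothing. This pair has zero homology by Theorem~\ref{thm:invariance}. Lemma~\ref{lem:carriers} shows that the cycle is null-homologous.

For $t$ and $t'$ sufficiently close, transport in the $I$ direction gives maps
\[\E_{B\times\{t\}}(T_1)\to\E_{B\times\{t'\}}(T_2)\to\E_{B\times\{t\}}(T_3)\to\E_{B\times\{t'\}}(T_4).\]
Both two-fold composites are inclusions, hence homology equivalences. So all three maps are homology equivalences. Finitely many such steps join $0$ to $1$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $h_b\colon X\to E_b$ be a topological trivialization as in the definition of formal triviality. The manifold $T$ has no 4-handles. Hence its smooth and topological codimension zero immersions are classified, in families, by their derivatives. This is the Smale--Hirsch theorem and its topological version \cite{Lees,Gau}. Formal triviality therefore gives topological immersions $\iota_{b,t}\colon T\to E_b$, standard near $K_0$ and for $b=b_0$, such that $\iota_{b,0}=h_b|_T$ and $\iota_{b,1}$ is a smooth family of smooth immersions.

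Pulling back the smooth structure of $E\times I$ gives a sliced smoothing of $T$ over $B\times I$. It is the product structure over $B\times\{1\}$, where the inclusion of $K$ defines a section of $\E_{B\times\{1\}}(T)\to B$. Homology equivalences induce isomorphisms on oriented bordism. So Proposition~\ref{prop:sliced} gives a closed oriented manifold $B'$ and a map
\[B'\to\E_{B\times\{0\}}(T),\]
whose projection $p\colon B'\to B$ is bordant to the identity. It lands in the path component of the inclusion over $b_0$, and by taking connected sums we may assume that $B'$ is connected.

Composing with $h$, we obtain smooth embeddings $e_{b'}$ of a fixed neighborhood of $K$ in the fibres of $p^*E$. By isotopy extension there is a compact neighborhood $N$ of $K$ such that each $e_{b'}|_N$ extends to a diffeomorphism $X\to E_{p(b')}$. These extensions form a principal bundle for the group of diffeomorphisms that fix $N$. Thus $p^*E$ is supported in $R_1$.

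For the last statement, let $E\to S^1$ be the mapping torus of $f$. The space $\Top(4)/O(4)$ is 2-connected, and its third homotopy group is $\Z/2$, detected by the Kirby--Siebenmann class \cite[Theorem~8.7A]{FQ}. So $E$ is formally trivial. The argument above gives a loop in $\E_{S^1\times\{0\}}(T)$, based at the inclusion, that projects to $S^1$ with degree one. This is a smooth isotopy between the germs of $\Id$ and $f$ along $K$. By isotopy extension, $f$ is isotopic to a diffeomorphism that is the identity near $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A compact subset of $R_1$ is the image, under a homeomorphism of $X$, of a subset of a smooth 1-handlebody. Since $X$ is simply-connected, it lies in the interior of a locally flat ball. Conversely, $K$ is topologically isotopic off any locally flat ball in $\Int X$, once the collar $K_0$ has been pushed away from it. By Corollary~\ref{cor:move}, every such ball is smoothly isotopic into $R_1$.

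Exhaust $R_1$ by compact sets $P_1\subseteq P_2\subseteq\cdots$. We construct locally flat balls $\Delta_j\subseteq\Int\Delta_{j+1}$ such that $P_j$ is smoothly isotopic into $\Int\Delta_j$. Given $\Delta_j$, choose a diffeomorphism $\theta$ isotopic to the identity with $\theta(\Delta_j)\subseteq R_1$. Choose a ball $\Delta$ containing $\theta(\Delta_j)\cup P_{j+1}$ in its interior, and put $\Delta_{j+1}=\theta^{-1}(\Delta)$.

By Brown's theorem \cite{Bro}, $R=\bigcup_j\Delta_j$ is homeomorphic to $\R^4$. Every compact subset of $R_1$ is smoothly isotopic into $R$. Hence a bundle supported in $R_1$ is also supported in $R$, and Theorem~\ref{thm:general} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:applications}]
Part (i) holds because a degree one map of closed oriented manifolds is injective on cohomology.

For (ii), elements of $\Diff_c(R)$ are topologically isotopic to $\Id$ by the Alexander trick. Conversely, if $f$ is topologically isotopic to $\Id$, then there is a smooth pseudo-isotopy $F$ from $\Id$ to $f$; see \cite[Theorem~2.5]{KMPW}. By Perron and Quinn \cite{Per,Q86,GGHKP}, $F$ is topologically isotopic to the identity relative to $X\times\{0\}\cup\partial X\times I$. So it is isotopic, relative to the entire boundary, to the track of a topological isotopy. That isotopy has zero Kirby--Siebenmann class, since $F$ is smooth. By Theorem~\ref{thm:general}, $f$ is isotopic to a diffeomorphism with compact support in $R_1$. As in the previous proof, the support can be isotoped into $R$.
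\end{proof}

\end{document}
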